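\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\Tr{\mathop{\mathrm{Tr}}\nolimits}
\def\Re{\mathop{\mathrm{Re}}\nolimits}
\def\Im{\mathop{\mathrm{Im}}\nolimits}
\def\supp{\mathop{\mathrm{supp}}\nolimits}
\def\diag{\mathop{\mathrm{diag}}\nolimits}
\newcommand{\ud}{\,\mathrm{d}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{A vector equilibrium problem for the two-matrix model\\ with potentials of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the biorthogonal polynomials $p_{n,n}$ of the Hermitian two-matrix model with polynomial potentials $V$ and $W$, where $W$ has any even degree $d\geq 4$. No symmetry or regularity is assumed. We show that the limiting zero distribution is the first component of the minimizer in a vector equilibrium problem for $d-1$ signed measures with Nikishin interaction. The external fields and the constraints are expressed in the critical values of $W(y)-zy$. The contours are selected by a max-min principle, and we prove that the maximum is attained by a system of contours with the S-property.

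If $V$ is even and $W$ is an even quartic, then the real and imaginary axes are optimal, and we recover the problems of Duits, Geudens, Kuijlaars and Mo. An explicit example shows that for $W(y)=y^6/6$ the contours may be forced off the axes.
\end{abstract}

\section{Introduction}

\subsection{Two-matrix model and biorthogonal polynomials}

Let $V$ and $W$ be non-constant real polynomials of even degree with positive leading coefficients, and let $\tau\neq0$ be real. In the two-matrix model, a pair of $n\times n$ Hermitian matrices is drawn from
\begin{equation}\label{eq:model}
\frac1{Z_n}e^{-n\Tr(V(M_1)+W(M_2)-\tau M_1M_2)}\ud M_1\ud M_2 .
\end{equation}
The associated biorthogonal polynomials $p_{k,n}$ and $q_{k,n}$ are monic of degree $k$ and satisfy $\langle p_{j,n},q_{k,n}\rangle=h_{k,n}\delta_{jk}$, where
\[
\langle p,q\rangle=\int_\R\int_\R p(x)q(y)e^{-n(V(x)+W(y)-\tau xy)}\ud x\ud y .
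\]
Their zeros are real and simple \cite{EMc}, and $p_{n,n}$ is the average characteristic polynomial of $M_1$. We write $\nu(p_{n,n})$ for the probability measure that gives mass $1/n$ to each zero of $p_{n,n}$.

Throughout the paper $d=\deg W\geq4$ and $r=d-1$. After rescaling the two matrices we may assume that
\[
\tau=1\qquad\text{and}\qquad W'\text{ is monic.}
\]

\subsection{A vector equilibrium problem in the even quartic case}\label{subsec:earlier}

We use the notation of logarithmic potential theory \cite{ST},
\[
U^\rho(z)=\int\log\frac1{|z-s|}\ud\rho(s),\qquad I(\rho,\rho')=\int U^\rho\ud\rho',\qquad I(\rho)=I(\rho,\rho).
\]
For $V(x)$ a multiple of $x^2$ and $W(y)=y^4/4+ty^2/2$, Duits, Geudens and Kuijlaars \cite{DGK} proved that $\nu(p_{n,n})$ tends to the first component of the minimizer of
\begin{equation}\label{eq:DGK}
\sum_{j=1}^3I(\rho_j)-\sum_{j=1}^2I(\rho_j,\rho_{j+1})+\int V_1\ud\rho_1+\int V_3\ud\rho_3 .
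\end{equation}
Here $\rho_1,\rho_2,\rho_3$ are positive measures on $\R$, $i\R$, $\R$ with masses $1$, $2/3$, $1/3$, and $\rho_2\leq\sigma_2$. The fields $V_1,V_3$ and the constraint $\sigma_2$ are explicit.

The problem \eqref{eq:DGK} first appeared for $t=0$ in \cite{DK}, see also \cite{Mo}. Duits, Kuijlaars and Mo \cite{DKM} extended it to all even polynomials $V$ and all $t$, and showed that it gives the limiting mean eigenvalue distribution of $M_1$ in regular cases. For much more general potentials, Guionnet \cite{Gui} proved convergence of the eigenvalue distribution and described the limit by a variational problem of a different, hydrodynamic, kind.

Two of the open problems in \cite[Section 4.3]{DKM2} concern the scope of \eqref{eq:DGK}. Problem (d) is to remove the assumption that the potentials are even. Problem (e) is to find a vector equilibrium problem for $d-1$ measures when $W$ has degree $d$. It is suggested there that S-curves will replace the imaginary axis, and that for $d\geq6$ they may be needed even for even potentials.

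\subsection{Aim of this paper}

We give a solution of these two problems. For every $V$ and $W$ we define a family of vector equilibrium problems, indexed by systems of contours. The class of systems depends only on $W$. We prove that the minimal energy has a maximum over this class, and that every maximizing system yields the limit of $\nu(p_{n,n})$.

The S-property and the max-min principle are due to Stahl \cite{Sta} and to Gonchar and Rakhmanov \cite{GR,Rak1}. The scalar problem in a polynomial field was solved in \cite{KS}, see also \cite{Ber}. Among the vector results, the closest to ours are those of Rakhmanov \cite{Rak2} on Angelesco systems, and those of Mart\'inez-Finkelshtein and Silva \cite{MS1,MS2} on critical measures attached to three-sheeted spectral curves.

Our proof uses the differential systems of Bertola, Eynard and Harnad \cite{BEH1,BEH2}. It also borrows two ideas from geometry. Katzarkov, Noll, Pandit and Simpson \cite{KNPS} showed that a linear system with a large parameter gives rise, along an ultrafilter, to a harmonic map into a building. Energy minimizing maps into buildings were studied by Gromov and Schoen \cite{GS}. The height fields of Section \ref{sec:heights} are maps of this kind, but we prove what we need about them directly.

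\section{Statement of main results}

\subsection{External fields and constraints}

For $z\in\C$, let $\omega_1(z),\dots,\omega_r(z)$ be the solutions of $W'(\omega)=z$, and put
\[
\theta_0(z)=\Re V(z),\qquad \theta_j(z)=\Re\big(z\omega_j(z)-W(\omega_j(z))\big),\quad j=1,\dots,r.
\]
A \emph{numbering} is a way of ordering the solutions at each $z$ that makes every $\theta_j$ continuous on $\C$. Ordering by the size of $\theta_j$ is one example. The $\theta_j$ are then locally Lipschitz, they are harmonic away from the curves where two of them coincide, and their sum is harmonic on $\C$. The external fields and the constraints are
\begin{equation}\label{eq:data}
V_j=\theta_{j-1}-\theta_j,\qquad \sigma_j=\frac1{2\pi}\Delta(\theta_0+\dots+\theta_{j-1}),\qquad j=1,\dots,r .
\end{equation}
Each $\sigma_j$ is a locally finite signed measure, and $\sigma_1=0$.

\subsection{Cut systems}

Let $e_0,\dots,e_{d-1}$ be the standard basis of $\C^d$, and let $H$ be the hyperplane of vectors whose coordinates add up to zero. By a \emph{path} we mean a curve in the $y$-plane that comes from infinity along a ray $\arg y=2\pi a/d$ and returns along a ray $\arg y=2\pi b/d$. Its class is $e_b-e_a\in H$. For example, the real line has class $e_0-e_{d/2}$. By linearity, $\int_\gamma q(y)e^{n(zy-W(y))}\ud y$ is defined for all $\gamma\in H$ and all polynomials $q$.

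For $\gamma\in H$, let $N^W_z(\gamma)$ be the infimum of all $h$ such that $\gamma$ is a linear combination of classes of paths on which $\Re(zy-W(y))<h$.

\begin{definition}
A \emph{cut system} $\cC$ consists of
\begin{itemize}
\item[(a)] a numbering;
\item[(b)] a closed set $\Gamma\supset\R$ that is a finite union of smooth arcs, possibly unbounded, and whose complement has finitely many components, called \emph{faces};
\item[(c)] for each face a basis $\gamma_1,\dots,\gamma_r$ of $H$ such that
\begin{equation}\label{eq:atinfinity}
N^W_z(\gamma_j)\leq\theta_j(z),\qquad j=1,\dots,r,
\end{equation}
for all sufficiently large $z$ in the face.
\end{itemize}
We extend each basis to a basis of $\C^d$ by taking $\gamma_0=e_0$ in the upper half-plane and $\gamma_0=e_{d/2}$ in the lower half-plane.
\end{definition}

Condition \eqref{eq:atinfinity} holds, for instance, if $\gamma_j$ is the path of steepest descent through $\omega_j(z)$. On bounded faces the bases are arbitrary. One may view a cut system as a deformation of the Riemann-Hilbert problem of \cite{BEH2}, with the changes of basis as jump matrices.

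For $S\subset\{0,\dots,r\}$, let $\Gamma_S\subset\Gamma$ be the set of points that lie in the closures of two faces on which the spans of $\{\gamma_j: j\in S\}$ are different.

\subsection{Vector equilibrium problem}

The vector equilibrium problem for $\cC$ is to minimize
\begin{equation}\label{eq:energy}
E(\vec\rho\,)=\sum_{j=1}^rI(\rho_j)-\sum_{j=1}^{r-1}I(\rho_j,\rho_{j+1})+\sum_{j=1}^r\int V_j\ud\rho_j
\end{equation}
over all vectors $\vec\rho=(\rho_1,\dots,\rho_r)$ of signed measures of finite energy that are \emph{admissible}, in the sense that
\begin{itemize}
\item[(a)] $\rho_j$ has total mass $m_j=1-(j-1)/r$;
\item[(b)] for every $S\subset\{0,\dots,r\}$,
\begin{equation}\label{eq:constraint}
\sum_{j\in S}(\rho_{j+1}-\rho_j)\leq\sum_{j\in S}(\sigma_{j+1}-\sigma_j)\qquad\text{on }\C\setminus\Gamma_S ,
\end{equation}
where $\rho_0=\rho_{r+1}=\sigma_0=\sigma_{r+1}=0$.
\end{itemize}

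\paragraph{Meaning of the constraints.}
The choices $S=\{1,\dots,r\}$ and $S=\{0\}$ say that $\rho_1$ is a probability measure on $\R$. Outside $\Gamma$ we have $\rho_j=\sigma_j$ for all $j$. Consider an arc across which the only change of basis is $\gamma_j\mapsto\gamma_j+c\gamma_i$ with $c\neq0$. There \eqref{eq:constraint} allows one positive measure $\lambda$ on the arc. If $i<j$, then $\rho_k=\sigma_k-\lambda$ for $i<k\leq j$, which is an upper constraint. If $j<i$, then $\rho_k=\sigma_k+\lambda$ for $j<k\leq i$. In both cases $\rho_k=\sigma_k$ for the remaining $k$.

\paragraph{Precise definition of the energy.}
Signed measures of finite energy do not form a complete space, so we work in the completion. Let $L(z)=\log^+|z|$ and let $\kappa$ be normalized arc length on the unit circle. A component of mass $m_j$ and finite energy is a real distribution
\[
\rho_j=m_j\kappa+\rho_j^\circ,\qquad\rho_j^\circ=-\frac1{2\pi}\Delta g_j,\qquad\nabla g_j\in L^2(\C).
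\]
Its potential is $U^{\rho_j}=g_j-m_jL$ up to a constant, and $I(\rho_i^\circ,\rho_j^\circ)=\frac1{2\pi}\int\nabla g_i\cdot\nabla g_j$. Integrals without an indicated measure are with respect to area. For $R>1$, let $\chi_R$ be equal to $1$ for $|z|\leq R$, to $0$ for $|z|\geq R^2$, and to $2-\log|z|/\log R$ in between. In the spirit of \cite{HK} we define
\begin{equation}\label{eq:energy2}
E(\vec\rho\,)=\sum_{j=1}^rI(\rho_j^\circ)-\sum_{j=1}^{r-1}I(\rho_j^\circ,\rho_{j+1}^\circ)
+\lim_{R\to\infty}\Big(\sum_{j=1}^r\int\chi_RV_j\ud\rho_j-\frac dr\int\chi_RL\ud\rho_1\Big).
\end{equation}
Since $U^\kappa=-L$, this agrees with \eqref{eq:energy} when the integrals in \eqref{eq:energy} converge absolutely. For admissible vectors the limit exists in $(-\infty,+\infty]$, see Lemma \ref{lem:admissible}.

Our main result is the following.

\begin{theorem}\label{th:main}
Let $V$ and $W$ be non-constant real polynomials of even degree with positive leading coefficients, with $\deg W\geq4$ and $W'$ monic.
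\begin{itemize}
\item[\rm(a)] For every cut system $\cC$, the functional $E$ has a finite minimum $\cE(\cC)$ over the admissible vectors, and a unique minimizer $\vec\nu^{\,\cC}$.
\item[\rm(b)] The maximum $\cE^*=\max_\cC\cE(\cC)$ is attained. We call a maximizing cut system \emph{optimal}.
\item[\rm(c)] The measures $\nu(p_{n,n})$ have a weak limit $\nu_1$, and $\nu_1=\nu_1^\cC$ for every optimal $\cC$. More generally, every cut system satisfies
\[
I(\nu_1^\cC-\nu_1)\leq2\big(\cE^*-\cE(\cC)\big).
\]
\end{itemize}
\end{theorem}

Theorem \ref{th:main} is proved in Section \ref{sec:main}. We will see in Lemma \ref{lem:coeff} that the recurrence coefficients of the $p_{k,n}$ are bounded. By a theorem of Hardy \cite[Theorem 1.2]{Har}, zeros and eigenvalues then have the same limiting moments. So $\nu_1$ is also the almost sure limit of the eigenvalue distribution of $M_1$.

\subsection{S-curves}

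Optimality can be checked by a local condition. For $w=(w_0,\dots,w_r)$ we write $w_S=\sum_{j\in S}w_j$. For a subspace $\xi\subset\C^d$ and $|S|=\dim\xi$, we write $\xi_S$ for the Pl\"ucker coordinates of $\xi$ in the basis $\gamma_0,\dots,\gamma_r$ of a face.

\begin{definition}\label{def:S}
Let $\vec\nu$ be an admissible vector for $\cC$ with $E(\vec\nu)<\infty$, such that the functions $U^{\nu_j}+m_jL$ are bounded and continuous. The pair $(\cC,\vec\nu)$ has the \emph{S-property} if there are constants $\ell_j$ for which the functions
\begin{equation}\label{eq:u}
u_j=\theta_j+U^{\nu_{j+1}}-U^{\nu_j}+\ell_j,\qquad j=0,\dots,r,
\end{equation}
satisfy the following. For every subspace $\xi\subset\C^d$, the function $\max\{u_S:\xi_S\neq0\}$, defined face by face, extends to a continuous subharmonic function on $\C$.
\end{definition}

On an arc with change of basis $\gamma_j\mapsto\gamma_j+c\gamma_i$ and measure $\lambda$ as above, this takes a familiar form. We have $u_i\leq u_j$ on the arc, with equality on $\supp(\lambda)$, and on $\supp(\lambda)$ the normal derivatives of $u_i-u_j$ to the two sides are equal.

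\begin{theorem}\label{th:S}
If $(\cC,\vec\nu)$ has the S-property, then $\cC$ is optimal and $\vec\nu=\vec\nu^{\,\cC}$.
\end{theorem}

\begin{theorem}\label{th:exist}
There is a pair $(\cC,\vec\nu)$ with the S-property such that
\begin{itemize}
\item[\rm(a)] the numbering, and hence $V_2,\dots,V_r$ and $\sigma_2,\dots,\sigma_r$, depends only on $W$;
\item[\rm(b)] each $\nu_j$ is a finite signed measure carried by $\R$ and finitely many bounded analytic arcs, with a bounded density with respect to arc length;
\item[\rm(c)] $\nu_j\leq\sigma_j$ on $\C\setminus\R$ for $j=2,\dots,r$.
\end{itemize}
\end{theorem}

Unlike in \eqref{eq:DGK}, we do not assert that $\nu_2,\dots,\nu_r$ are positive, and one arc may involve several components. The contours are not given in closed form.

\subsection{Quartic and sextic potentials}

Our last result places \eqref{eq:DGK} within Theorem \ref{th:main}. It also confirms, for the problem \eqref{eq:energy}, that symmetry does not keep the contours on the axes when $d=6$.

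\begin{theorem}\label{th:examples}
\begin{itemize}
\item[\rm(a)] Let $V$ be even and $W(y)=y^4/4+ty^2/2$ with $t\in\R$. There is an optimal cut system with $\Gamma=\R\cup i\R$ whose minimizer is the minimizer of \eqref{eq:DGK}. In particular, $\nu(p_{n,n})$ tends to the first component of that minimizer, also in singular cases.
\item[\rm(b)] Let $W(y)=y^6/6$ and $V(x)=x^2/(2b)$, where $b=\frac{140}{27}a^4$ and $a=(27/130)^{1/6}$. For every optimal cut system, the set $\bigcup_j\supp(\sigma_j-\nu_j^\cC)\subset\Gamma$ contains the four points
\[
\tfrac43a^5s,\qquad s^2=\tfrac13(-5\pm i\sqrt3).
\]
These points do not belong to $\R\cup i\R$.
\end{itemize}
\end{theorem}

\subsection{Overview of the rest of the paper}

Section \ref{sec:heights} contains the linear algebra that we use. In Section \ref{sec:dual} we pass from the equilibrium problem to a dual Dirichlet problem. In this form different cut systems can be compared, which leads to Theorem \ref{th:S} in Section \ref{sec:S}. Sections \ref{sec:recurrence} and \ref{sec:asymptotic} deal with the biorthogonal polynomials and with the limit of their differential system. From this limit we build a pair with the S-property in Section \ref{sec:main}. Theorem \ref{th:examples} is proved in Section \ref{sec:examples}.

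\section{Preliminaries on heights}\label{sec:heights}

\subsection{Heights and height fields}

A \emph{height} on a finite dimensional complex vector space is a function of the form
\[
N\Big(\sum_jc_j\gamma_j\Big)=\max\{w_j:c_j\neq0\},\qquad N(0)=-\infty,
\]
where $(\gamma_j)$ is a basis and $w_j\in\R$. We call the basis \emph{adapted} and the $w_j$ the \emph{weights}. A height is determined by its \emph{sublevel spaces} $\{N\leq h\}$, and the weights are the values of $h$ where the dimension jumps. For a subspace $\xi$, let $N[\xi]$ be the minimum of $\sum N(\delta_i)$ over all bases $(\delta_i)$ of $\xi$. Two chains of subspaces always have a common basis, and this gives the following standard facts.
\begin{itemize}
\item[(H1)] For any basis $(\delta_j)$, the sum $\sum N(\delta_j)$ is at least the sum of the weights, with equality exactly when the basis is adapted.
\item[(H2)] In any adapted basis, $N[\xi]=\max\{w_S:\xi_S\neq0\}$.
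\item[(H3)] For a complete flag $\{0\}=F_0\subset F_1\subset\cdots$ there is an adapted basis with $\gamma_k\in F_k\setminus F_{k-1}$. For such a basis $N(\gamma_k)=N[F_k]-N[F_{k-1}]$. So these differences are the weights in some order.
\end{itemize}

A \emph{height field} is a family $(N_z)_{z\in\C}$ of heights such that the functions $z\mapsto N_z(\gamma)$, $\gamma\neq0$, are equicontinuous at each point, and the ordered weights $w_{(1)}\leq w_{(2)}\leq\cdots$ belong to the Sobolev space $H^1_{\rm loc}$. The weights are then continuous. On the open set $\{w_{(k)}<w_{(k+1)}\}$ the sublevel space of dimension $k$ is locally constant. We put
\[
|\nabla N|^2=\sum_k|\nabla w_{(k)}|^2 .
\]

We use two facts on Sobolev functions without further mention. Two functions in $H^1_{\rm loc}$ have the same gradient almost everywhere on the set where they agree. A continuous function that agrees at each point with one of finitely many continuous $H^1_{\rm loc}$ functions is in $H^1_{\rm loc}$, and likewise for locally Lipschitz functions. In particular, $|\nabla N|^2$ can be computed from any continuous ordering of the weights.

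\begin{lemma}\label{lem:NW}
$N^W$ is a height field on $H$ with weights $\theta_1,\dots,\theta_r$.
\end{lemma}

\begin{proof}
Let $f(y)=zy-W(y)$, and let $G$ be a component of $\{\Re f<h\}$. It is simply connected by the maximum principle, and $f$ maps it properly onto a half-plane. Counting the preimages of a large negative number, we see that the degree $k\geq1$ of this map is the number of rays $\arg y=2\pi a/d$ whose tails lie in $G$. By the Riemann-Hurwitz formula, $G$ contains $k-1$ critical points. Hence the classes of paths in $\{\Re f<h\}$ span a space $H_z(h)$ of dimension $\#\{j\geq1:\theta_j(z)<h\}$. This identifies the weights.

A path in $\{\Re f<h\}$ stays in this set when $z$ changes slightly. So $H_z(h)\subset H_{z'}(h)$ for $z'$ near $z$. If $h$ is not a weight at $z$, then the dimensions are equal, and so are the spaces. Equicontinuity follows.
\end{proof}

\subsection{The cone of a cut system}

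Fix a cut system. A vector of functions $w=(w_0,\dots,w_r)$ defines, on the closure of each face, a height on $\C^d$ with adapted basis $(\gamma_j)$ and weights $w_j$. We say that $w$ is \emph{compatible} at $z$ if all faces with $z$ in their closure give the same height $N_z^w$. Let $\cK$ be the set of vectors of continuous $H^1_{\rm loc}$ functions that are compatible everywhere. For $w\in\cK$, the family $N^w$ is a height field with $|\nabla N^w|^2=|\nabla w|^2$.

Let $\mathbf 1_S$ be the indicator vector of $S$, and $\mathbf 1=(1,\dots,1)$. We have
\begin{equation}\label{eq:layers}
w=(\max_jw_j)\mathbf 1-\sum_Sa_S\mathbf 1_S,\qquad a_S=\Big(\min_{j\notin S}w_j-\max_{j\in S}w_j\Big)^+,
\end{equation}
where $S$ runs over the non-empty proper subsets of $\{0,\dots,r\}$.

\begin{lemma}\label{lem:cone}
The following are equivalent.
\begin{itemize}
\item[\rm(a)] $w$ is compatible at $z$.
\item[\rm(b)] $w_i(z)\leq w_j(z)$ whenever $(\gamma_k)$ and $(\gamma_k')$ are the bases of two faces with $z$ in their closure and $\gamma_i$ occurs in the expansion of $\gamma_j'$.
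\item[\rm(c)] $a_S(z)=0$ for every $S$ with $z\in\Gamma_S$.
\end{itemize}
In particular, the values $w(z)$ that are compatible at $z$ form a convex cone.
\end{lemma}

\begin{proof}
Condition (b) says that each of the two heights is at most the other, so it is equivalent to (a). Assume (b) and $a_S(z)>0$. Then each $\gamma_j'$ with $j\in S$ is a combination of the $\gamma_i$ with $i\in S$, so $z\notin\Gamma_S$. Assume (c) and $w_i(z)>w_j(z)$. Then $a_S(z)>0$ for $S=\{k:w_k(z)\leq w_j(z)\}$. So the two spans agree, and $\gamma_i$ does not occur in $\gamma_j'$.
\end{proof}

We define the reference vector $\Theta$ by
\[
\Theta_0=\theta_0-L,\qquad\Theta_j=\theta_j+L/r,\quad j=1,\dots,r .
\]
Note that $|\nabla\Theta|^2$ does not depend on the numbering.

\begin{lemma}\label{lem:Theta}
Outside a compact set, $\Theta$ is compatible and $N^\Theta$ does not depend on the cut system.
\end{lemma}

\begin{proof}
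By \eqref{eq:atinfinity}, Lemma \ref{lem:NW} and (H1), the height given by $\Theta$ on any face restricts to $N_z^W+L(z)/r$ on $H$ when $z$ is large. On $\gamma_0+\gamma$ with $\gamma\in H$ it equals $\max(\Theta_0,N_z^W(\gamma)+L/r)$. For large real $z$ the two choices of $\gamma_0$ give the same result. Indeed, they differ by an element of $H$, and $\Theta_0>\Theta_j$ for $j\geq1$ because $\theta_j=O(|z|^{d/r})$ and $d/r<2$.
\end{proof}

\section{The equilibrium problem for a fixed cut system}\label{sec:dual}

For vectors of functions we write
\[
D(f,g)=\frac1{2\pi}\int\sum_{j=0}^r\nabla f_j\cdot\nabla g_j,\qquad D(f)=D(f,f).
\]
To a vector $\vec\rho$ of finite energy with masses $m_j$ we attach its \emph{potential vector}
\[
v_j=\theta_j+U^{\rho_{j+1}}-U^{\rho_j},\qquad j=0,\dots,r.
\]
Up to additive constants, the potential vectors are exactly the $v\in H^1_{\rm loc}$ for which $\sum v_j$ is harmonic and $D(v-\Theta)<\infty$. Condition \eqref{eq:constraint} says that $v_S$ is subharmonic on $\C\setminus\Gamma_S$. For an admissible vector, $\rho_1$ is a positive distribution on $\R$, hence a measure. Its mass is $\lim\int\chi_R\ud\rho_1=1$, because $\int|\nabla\chi_R|^2\to0$.

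\begin{lemma}\label{lem:admissible}
The vector $\vec\rho$ is admissible if and only if $D(f,v)\geq0$ for all compactly supported $f\in\cK$. In that case $D(\chi_R\Theta,v)$ is non-decreasing for large $R$, and
\begin{equation}\label{eq:energy3}
E(\vec\rho\,)=\tfrac12D(v-\Theta)+\lim_{R\to\infty}D(\chi_R\Theta,v).
\end{equation}
\end{lemma}

\begin{proof}
If $g\geq0$ is a test function on $\C\setminus\Gamma_S$, then $-g\mathbf 1_S\in\cK$ by Lemma \ref{lem:cone}(c). The inequalities $D(-g\mathbf 1_S,v)\geq0$ express that $v_S$ is subharmonic there. Conversely, let $\vec\rho$ be admissible and decompose $f$ as in \eqref{eq:layers}. The first term does not contribute to $D(f,v)$. Each $a_S$ is the $H^1$ limit as $\varepsilon\to0+$ of $(a_S-\varepsilon)^+$, which has compact support in $\C\setminus\Gamma_S$. So $D(f,v)\geq0$.

Monotonicity follows by taking $f=(\chi_{R'}-\chi_R)\Theta$ with $R'>R$, see Lemma \ref{lem:Theta}. The quadratic part of \eqref{eq:energy2} is $\frac12D(v-\Theta)$. The expression under the limit is
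\[
\sum_{j=0}^r\int\chi_R\Theta_j\ud(\rho_{j+1}-\rho_j)=D(\chi_R\Theta,v-\theta).
\]
It remains to see that $D(\chi_R\Theta,\theta)=0$. The term $j=0$ vanishes since $\theta_0$ is harmonic. By conformal invariance, the substitution $z=W'(\omega)$ turns the other terms into one Dirichlet product in the $\omega$-plane. Its factors are a compactly supported function and the harmonic function $\Re(\omega W'(\omega)-W(\omega))$, so it vanishes too.
\end{proof}

Let $\cK_0$ be the set of $w\in\cK$ that equal $\Theta$ outside a compact set. It is convex and contains $(1-\chi_R)\Theta$ for large $R$. For $w=\Theta+\phi\in\cK_0$ we put
\[
J(w)=\frac1{4\pi}\int\big(|\nabla\Theta|^2-|\nabla w|^2\big)=-D(\phi,\Theta)-\tfrac12D(\phi).
\]

\begin{lemma}\label{lem:dual}
\begin{itemize}
\item[\rm(a)] For admissible $\vec\rho$ and $w\in\cK_0$ we have $E(\vec\rho\,)\geq J(w)+\frac12D(v-w)$.
\item[\rm(b)] Suppose that $J$ is bounded above on $\cK_0$. Then $E$ has a unique minimizer and $\cE(\cC)=\sup J$. If $v$ is the potential vector of the minimizer, then $D(v-w^k)\to0$ for every sequence $(w^k)$ that maximizes $J$.
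\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $v=\Theta+\psi$ and $w=\Theta+\phi$. For large $R$ we have $\chi_R\Theta+\phi=\chi_Rw\in\cK$, so $D(\chi_R\Theta,v)\geq-D(\phi,v)$. By \eqref{eq:energy3},
\[
E(\vec\rho\,)\geq\tfrac12D(\psi)-D(\phi,\psi)-D(\phi,\Theta)=J(w)+\tfrac12D(\psi-\phi).
\]

(b) Let $w^k=\Theta+\phi^k$ be a maximizing sequence. By the parallelogram law, $\nabla\phi^k$ converges in $L^2$ to a gradient $\nabla\psi$. Put $v=\Theta+\psi$. Suppose that $w^k+f^k\in\cK_0$ and that $D(f^k)$ is bounded. For $0<s\leq1$ we have
\[
J(w^k)-sD(f^k,w^k)-\tfrac12s^2D(f^k)=J(w^k+sf^k)\leq\sup J.
\]
Letting $k\to\infty$ and then $s\to0$, we get $\liminf D(f^k,w^k)\geq0$.

First take $f^k=f\in\cK$ with compact support. This gives $D(f,v)\geq0$. The choice $f=\pm g\mathbf 1$ shows that $\sum v_j$ is harmonic. So $v$ is the potential vector of an admissible $\vec\rho$. Next take $f^k=-\chi_R\Theta-\phi^k$ with $R$ large. Since $-D(\phi^k,w^k)=J(w^k)-\frac12D(\phi^k)$, we obtain
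\[
D(\chi_R\Theta,v)\leq\sup J-\tfrac12D(\psi).
\]
Thus $E(\vec\rho\,)\leq\sup J$. By part (a), $\vec\rho$ is a minimizer and there is no other one.
\end{proof}

\section{Proof of Theorem \ref{th:S}}\label{sec:S}

\subsection{A Dirichlet principle}

Let $N$ be a height field on $\C^d$ with ordered weights $u_{(1)},\dots,u_{(d)}$, and put $s_k=u_{(1)}+\dots+u_{(k)}$. Suppose that for each subspace $\xi$ we are given a continuous subharmonic function $\beta_\xi\in H^1_{\rm loc}$, with $\beta_{\{0\}}=0$. For a complete flag $F$ we write $g_k^F=\nabla(\beta_{F_k}-\beta_{F_{k-1}})$. We say that $(\beta_\xi)$ \emph{calibrates} $N$ if
\begin{itemize}
\item[(i)] every $s_k$ is superharmonic, and $s_d=\beta_{\C^d}$;
\item[(ii)] $\sum_k|g_k^F|^2=|\nabla N|^2$ almost everywhere, for every $F$;
\item[(iii)] for $z$ outside a compact set, $\beta_\xi(z)=s_{\dim\xi}(z)$ for every non-zero sublevel space $\xi$ of $N_z$.
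\end{itemize}

\begin{lemma}\label{lem:Dirichlet}
Let $(\beta_\xi)$ calibrate $N$. Let $\widetilde N$ be a height field with ordered weights $w_{(k)}$ that agrees with $N$ outside a compact set. Let $F(z)$ be a measurable choice, with countably many values, of a complete flag containing the sublevel spaces of $\widetilde N_z$. Then for every large disk $B$,
\[
\int_B\sum_{k=1}^d\big|\nabla w_{(k)}-g_k^{F(z)}\big|^2\leq\int\big(|\nabla\widetilde N|^2-|\nabla N|^2\big).
\]
\end{lemma}

Such a choice $F(z)$ always exists, since each set $\{w_{(k)}<w_{(k+1)}\}$ has countably many components.

\begin{proof}
Let $B=\{|z|<R\}$ contain the compact sets in the hypotheses. Put $\chi=\chi_R$, $g_k=g_k^{F(z)}$ and $a_k=w_{(k+1)}-w_{(k)}$. Summation by parts gives
\begin{equation}\label{eq:Abel}
\sum_{k=1}^d\nabla(\chi w_{(k)})\cdot g_k=\nabla(\chi w_{(d)})\cdot\nabla s_d-\sum_{k=1}^{d-1}\nabla(\chi a_k)\cdot\nabla\beta_{F_k(z)} .
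\end{equation}
The first term on the right has integral zero, because $s_d$ is harmonic. The gradient of $\chi a_k$ vanishes almost everywhere on $\{a_k=0\}$. On a component $G$ of $\{a_k>0\}$ the space $F_k(z)$ is a constant $\xi$. The function $\chi a_k1_G$ is non-negative, has compact support and belongs to $H^1$, so $\int_G\nabla(\chi a_k)\cdot\nabla\beta_\xi\leq0$. By (ii) we may sum over $G$. Hence \eqref{eq:Abel} has a non-negative integral.

The same summation, with $u_{(k)}$ in place of $w_{(k)}$ and the superharmonic functions $s_k$ in place of $\beta_{F_k(z)}$, gives
\begin{equation}\label{eq:uu}
\int\sum_k\nabla(\chi u_{(k)})\cdot\nabla u_{(k)}\leq0 .
\end{equation}
By (iii), the integrand in \eqref{eq:uu} agrees with \eqref{eq:Abel} almost everywhere outside $B$. Subtracting and using (ii), we find
\[
\int_B\sum_k\nabla w_{(k)}\cdot g_k\geq\int_B|\nabla N|^2=\int_B\sum_k|g_k|^2 .
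\]
The lemma follows on expanding the square.
\end{proof}

\subsection{Comparison of cut systems}

Theorem \ref{th:S} is contained in the following statement.

\begin{proposition}\label{prop:compare}
Let $(\cC^*,\vec\nu)$ have the S-property, with $u$ as in \eqref{eq:u}. Then $\vec\nu$ is the minimizer for $\cC^*$. Every cut system $\cC$ has a unique minimizer, of finite energy $\cE(\cC)$, and its potential vector $v$ satisfies
\begin{equation}\label{eq:stability}
\cE(\cC)+\frac1{4\pi}\int\min_\varpi\sum_{j=0}^r|\nabla v_j-\nabla u_{\varpi(j)}|^2\leq E(\vec\nu).
\end{equation}
The minimum is taken pointwise over the permutations $\varpi$ with $\varpi(0)=0$.
\end{proposition}

\begin{proof}
We mark objects that belong to $\cC^*$ with a star. Definition \ref{def:S}, applied to lines $\xi$, shows that $u\in\cK^*$. Let $N=N^u$ and $\beta_\xi=N[\xi]$. By (H2), these are the subharmonic functions of Definition \ref{def:S}. They calibrate $N$. Indeed, (i) holds because $s_d=\sum u_j$ is harmonic and $s_d-s_k=\max_{\dim\xi=d-k}\beta_\xi$, (ii) follows from (H3), and (iii) is clear.

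Put $\psi=u-\Theta^*$, $\chi=\chi_R$ and $w^R=\Theta^*+\chi\psi$. For large $R$ we have $w^R\in\cK_0^*$ by Lemmas \ref{lem:cone} and \ref{lem:Theta}. Since $\psi$ is bounded and $D(\psi)<\infty$, we have $D((1-\chi)\psi)\to0$ as $R\to\infty$. By \eqref{eq:uu},
\[
D(\chi\Theta^*,u)\leq-D(\chi\psi,u)=J(w^R)-\tfrac12D(\psi)+o(1).
\]
Hence $E(\vec\nu)\leq\liminf J(w^R)$. By Lemma \ref{lem:dual}(a), $J(w^R)\to E(\vec\nu)$ and $\vec\nu$ is the minimizer for $\cC^*$.

Now let $\cC$ be any cut system and let $w\in\cK_0$. For large $R$, define $\widetilde N$ as follows. On $|z|\leq R$ it is $N^w$. On $|z|\geq R$ it is the height with the bases of $\cC^*$ and the weights $\Theta^*+(1-\chi)\psi$. These weights are compatible by convexity, and the two definitions agree on $|z|=R$ by Lemma \ref{lem:Theta}. So $\widetilde N$ is a height field, equal to $N$ for $|z|\geq R^2$. Since $|\nabla w|^2=|\nabla\Theta^*|^2$ for $|z|>R$, we have almost everywhere
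\[
|\nabla\widetilde N|^2-|\nabla N|^2=|\nabla w|^2-|\nabla w^R|^2-2\sum_j\nabla(\chi\psi_j)\cdot\nabla((1-\chi)\psi_j).
\]
The integral of the right-hand side is $4\pi(J(w^R)-J(w))+o(1)$.

We apply Lemma \ref{lem:Dirichlet}. For $|z|<R$ in a face of $\cC$, we let $F(z)$ be the flag obtained by listing the $\gamma_j$ in increasing order of $w_j(z)$. By (H3), the $g_k^{F(z)}$ are almost everywhere a permutation of the $\nabla u_j$. The one that corresponds to $\gamma_0$ is $\nabla u_0$. This is because $\gamma_0$ is the same in both cut systems, so that $N[\xi+\C\gamma_0]=N[\xi]+u_0$ for $\xi\subset H$. Letting $R\to\infty$, we obtain
\[
J(w)+\frac1{4\pi}\int\min_\varpi\sum_j|\nabla w_j-\nabla u_{\varpi(j)}|^2\leq E(\vec\nu).
\]
Thus $J$ is bounded above and Lemma \ref{lem:dual}(b) applies. Taking $w$ along a maximizing sequence and using Fatou's lemma, we get \eqref{eq:stability}.
\end{proof}

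\section{Preliminaries on recurrence coefficients}\label{sec:recurrence}

We drop the index $n$ from $p_{k,n}$, $q_{k,n}$ and $h_{k,n}$. The letters $c$ and $C$ denote positive constants that depend only on $V$ and $W$, and $n$ is assumed to be large.

\subsection{Results from the literature}

Let $Q_k(x)=\int_\R q_k(y)e^{n(xy-W(y))}\ud y$. Consider the density \eqref{eq:model} on pairs of $k\times k$ matrices, keeping the factor $n$ in the exponent. The average characteristic polynomial of $M_1$ is then $p_k$. The one-point function of its eigenvalues is $e^{-nV}\sum_{j<k}p_jQ_j/h_j$, and all $h_j$ are positive, see \cite{EyM,BEH1}. The one-point function is non-negative with integral $k$. Taking the difference for the sizes $k+1$ and $k$, we get
\begin{equation}\label{eq:L1}
\int_\R|p_kQ_k|e^{-nV}\ud x\leq(2k+1)h_k .
\end{equation}
We also use that the zeros of $p_k$ and $p_{k+1}$ interlace, as do those of $q_k$ and $q_{k+1}$ \cite[Theorem 2.1]{DGK}.

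\subsection{Bounds on zeros and coefficients}

\begin{lemma}\label{lem:zeros}
There is $x_0>0$, independent of $n$, such that the zeros of $p_k$ and $q_k$ lie in $[-x_0,x_0]$ for all $k\leq2n$.
\end{lemma}

\begin{proof}
In the model of size $k$, the eigenvalues of $M_1$ have a density proportional to
\[
\prod_{i<j}(x_i-x_j)^2e^{-n\sum V(x_i)}F(x),\qquad F(x)=\int e^{-n\Tr(W(M)-\diag(x)M)}\ud M .
\]
Let $\mathbb E_x$ be the expectation over $M$ defined by the last integral, so that $\partial_i\log F=n\mathbb E_xM_{ii}$. Multiplying the $i$th row and the $i$th column of $M$ by $s$ is a change of variables with Jacobian $s^{2k}$. Differentiating at $s=1$ gives
\[
\mathbb E_x(MW'(M))_{ii}=x_i\,\mathbb E_xM_{ii}+k/n .
\]
Since $yW'(y)\geq cy^d-C$, Jensen's inequality bounds the left-hand side from below by $c(\mathbb E_xM_{ii})^d-C$. Therefore $|\partial_i\log F|\leq Cn(1+|x_i|^{1/r})$.

Given the other eigenvalues, $x_1$ thus has a density proportional to $P^2e^{-n\widetilde V}$, where $P$ is a real polynomial of degree less than $2n$ and $|\widetilde V-V|\leq C(1+|x|^{d/r})$. Expansion in Legendre polynomials gives $P(x)^2\leq C^n(1+|x|)^{4n}\int_{-1}^1P(s)^2\ud s$. Since $d/r<2$, the density of $x_1$ is at most $e^{n(C-cx^2)}$.

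Let $z$ be real with $|z|\geq x_0\geq1$. We split $p_k(z)/z^k=\mathbb E\prod(1-x_i/z)$ according to whether all $|x_i|$ are at most $x_0/2$. If $x_0$ is large, this event has probability at least $1/2$, and
\[
\frac{p_k(z)}{z^k}\geq2^{-2n-1}-2n\int_{|x|>x_0/2}(1+|x|)^{2n}e^{n(C-cx^2)}\ud x>0 .
\]
For $q_k$ we interchange $V$ and $W$. The bound on the derivative is then $Cn(1+|x_i|)$, which suffices because $\deg W\geq4$.
\end{proof}

Define the matrices $X$ and $Y$ by
\[
yq_k=\sum_lY_{kl}q_l,\qquad W'q_k-\tfrac1nq_k'=\sum_lX_{kl}q_l .
\]
Integration by parts gives $\langle xp,q\rangle=\langle p,W'q-q'/n\rangle$ and $\langle p,yq\rangle=\langle V'p-p'/n,q\rangle$. Hence
\begin{equation}\label{eq:prec}
x\,\frac{p_l}{h_l}=\sum_kX_{kl}\frac{p_k}{h_k},
\end{equation}
and both matrices are banded, as in \cite{BEH1}. More precisely, $Y_{kl}=0$ unless $k-\deg V<l\leq k+1$, and $X_{kl}=0$ unless $k-1\leq l\leq k+r$. The outer entries of $X$ are
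\[
X_{k,k+r}=1,\qquad X_{k,k-1}=\alpha_k:=h_k/h_{k-1}>0 .
\]

\begin{lemma}\label{lem:coeff}
For indices up to $3n/2$, the numbers $X_{kl}$, $Y_{kl}$ and $X_{kl}h_l/h_k$ are uniformly bounded, and $\alpha_k\geq ck/n$. Moreover, $|\log h_n|\leq Cn$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:zeros} and interlacing, for fixed $j$ the functions $y^jq_{k-j}(y)/q_k(y)$ are uniformly bounded on $|y|\geq2x_0$. They equal $1$ at infinity. Divide the recurrence for $yq_k$ by $q_k$ and compare Laurent coefficients. This gives a unitriangular system for the $Y_{kl}$, of bounded size and with bounded entries. So the $Y_{kl}$ are bounded. The same argument bounds the recurrence coefficients $X_{kl}h_l/h_k$ of the $p_l$. The $X_{kl}$ are bounded because $X_{kl}=W'(Y)_{kl}$ for $l\geq k$, and
\begin{equation}\label{eq:string}
\alpha_k+k/n=W'(Y)_{k,k-1}.
\end{equation}

For $j<i$ we have $h_jY_{ij}=\langle V'p_j,q_i\rangle$. This is $h_i$ times the coefficient of $p_i$ in $V'p_j$, which is bounded. Hence $|Y_{ij}|\leq C\alpha_{j+1}\cdots\alpha_i$. Since $Y$ is banded, $|Y_{ij}|\leq C\alpha_k$ whenever $j<k\leq i$. Every term on the right of \eqref{eq:string} contains such an entry, so $k/n\leq C\alpha_k$. The last statement follows from $h_n=h_0\alpha_1\cdots\alpha_n$, $|\log h_0|\leq Cn$ and $n!\geq(n/e)^n$.
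\end{proof}

\subsection{The differential system}

We define entire functions $f_k(z;\gamma)$, linear in $\gamma\in\C^d$, by
\[
f_k(z;\gamma)=\int_\gamma q_k(y)e^{n(zy-W(y))}\ud y\quad(\gamma\in H),\qquad
f_k(z;e_0)=\frac{e^{nV(z)}}{2\pi i}\int_\R\frac{Q_k(x)e^{-nV(x)}}{x-z}\ud x .
\]
The second formula is used for $\Im z>0$ and continued analytically. By the Plemelj formula, its right-hand side equals $f_k(z;e_{d/2})$ for $\Im z<0$. So it represents $f_k(z;\gamma_0)$ in both half-planes. Let $\Psi_n(z)$ be the $d\times d$ matrix with
\[
\Psi_n(z)\gamma=\big(f_k(z;\gamma)\big)_{k=n-1}^{n+r-1}.
\]
Let $\gamma\mapsto\gamma^*$ be the antilinear bijection of $\C^d$ that reflects paths in the real axis and sends $e_0$ to $-e_{d/2}$. Then
\begin{equation}\label{eq:symmetry}
\Psi_n(\bar z)\gamma^*=\overline{\Psi_n(z)\gamma}.
\end{equation}
We write $\Sigma(\gamma)$ for the sum of the coordinates of $\gamma$.

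\begin{lemma}\label{lem:Psi}
\begin{itemize}
\item[\rm(a)] We have $\Psi_n'=nA_n\Psi_n$, where $A_n$ is a matrix polynomial whose degree and coefficients are bounded in $n$.
\item[\rm(b)] For any basis $(\delta_j)$ of $H$, up to a non-zero constant whose modulus does not depend on $n$,
\[
\det\Psi_n(z)=h_{n-1}e^{nV(z)}\det\Big(\int_{\delta_j}y^{i-1}e^{n(zy-W(y))}\ud y\Big)_{i,j=1}^r .
\]
\item[\rm(c)] For $z\notin\R$ and $\gamma\in\C^d$,
\[
|f_k(z;\gamma_0)|\leq\frac{(2k+1)h_ke^{n\theta_0(z)}}{|p_k(z)|\,|\Im z|},\qquad
|\Psi_n(z)\gamma|\geq\frac{c\,|\Sigma(\gamma)|\,h_ne^{n\theta_0(z)}}{\max_{n-r\leq k\leq n}|p_k(z)|}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The function $Q_ke^{-nV}$ is orthogonal to polynomials of degree less than $k$. Together with integration by parts, this gives
\begin{equation}\label{eq:frec}
zf_k=\sum_lX_{kl}f_l-\delta_{k0}\frac{h_0}{2\pi i}\Sigma(\gamma)e^{nV(z)},
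\end{equation}
and $f_k'=n\sum_lY_{kl}f_l$ for $k\geq\deg V$. The last relation involves only $f_l$ with $l-k$ bounded. By \eqref{eq:frec}, for $k$ near $n$ these can be expressed in $f_{n-1},\dots,f_{n+r-1}$. We only have to divide by numbers $\alpha_l$ with $l$ near $n$, so (a) follows from Lemma \ref{lem:coeff}.

For (b), start with the determinant that has the rows $f_0,\dots,f_r$. By \eqref{eq:frec} with $k=0$, the last row may be replaced by $h_0\Sigma(\gamma)e^{nV}/(2\pi i)$, which vanishes on $H$. Replacing the rows $f_{k-1},\dots,f_{k+r-1}$ by $f_k,\dots,f_{k+r}$ multiplies the determinant by $\pm\alpha_k$. Doing this for $k=1,\dots,n-1$ gives (b).

By orthogonality, $p_k(z)$ times the Cauchy transform of $Q_ke^{-nV}$ is the Cauchy transform of $p_kQ_ke^{-nV}$. So the first bound in (c) follows from \eqref{eq:L1}. Next compute $\sum_{k<n}zp_kf_k/h_k$ once with \eqref{eq:prec} and once with \eqref{eq:frec}. The result is the Christoffel-Darboux identity
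\[
\frac{\Sigma(\gamma)}{2\pi i}e^{nV}=\sum_{k<n\leq l}\frac{p_k}{h_k}X_{kl}f_l-\frac{p_n}{h_{n-1}}f_{n-1}.
\]
With Lemma \ref{lem:coeff}, it gives the second bound.
\end{proof}

\section{Asymptotic analysis of the differential system}\label{sec:asymptotic}

We fix a free ultrafilter on $\mathbb N$ and take all limits in $n$ along it, so that every sequence in a compact set converges. We put
\[
\nu=\lim\nu(p_n),\qquad\mu=\lim\nu(q_n),\qquad A=\lim A_n,\qquad\ell=\lim\tfrac1n\log h_n ,
\]
and
\begin{equation}\label{eq:u0}
u_0=\theta_0+U^\nu+\ell\qquad\text{on }\C\setminus\R .
\end{equation}
By interlacing and Lemma \ref{lem:coeff}, the limits $\nu$, $\mu$ and $\ell$ do not change if the degree is shifted by a fixed integer.

\subsection{Behavior near infinity}

Let $\Omega=\{|z|\geq R,\ \Im z\geq0\}$ with $R$ large. In this section the $\omega_j$ are the analytic branches on $\Omega$, and the $\theta_j$ are numbered accordingly. Let $y_j=\omega_j+O(\omega_j^{-r})$ solve
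\begin{equation}\label{eq:yj}
W'(y)-\int\frac{\ud\mu(s)}{y-s}=z ,
\end{equation}
and put $\widetilde\theta_j=\Re(zy_j-W(y_j))-U^\mu(y_j)$. Since $y_j$ is an analytic function of $\omega_j$, we have
\begin{equation}\label{eq:eta}
\widetilde\theta_j=\theta_j+\tfrac1r\log|z|+\eta(\omega_j),
\end{equation}
where $\eta$ is harmonic in a neighborhood of infinity, $\eta(\infty)=0$ and $\eta(\bar\omega)=\eta(\omega)$.

\begin{lemma}\label{lem:saddle}
For large $R$, the set $\Omega$ is covered by finitely many relatively open sectors, each with a basis $\delta_1,\dots,\delta_r$ of $H$, such that the following hold in the sector.
\begin{itemize}
\item[\rm(a)] The basis is adapted to $N_z^W$, and $N_z^W(\delta_j)=\theta_j(z)$.
\item[\rm(b)] $\frac1n\log|\Psi_n(z)\delta_j|\to\widetilde\theta_j(z)$, and $y_j(z)$ is an eigenvalue of $A(z)$.
\item[\rm(c)] $\frac1n\log|\det\Psi_n(z)|\to\ell+\theta_0(z)+\dots+\theta_r(z)$.
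\end{itemize}
\end{lemma}

\begin{proof}
Put $z=|z|e^{i\varphi}$ and $y=|z|^{1/r}s$. Up to an additive constant, the phase $zy-W(y)$, with or without the extra term $\frac1n\log q_k(y)$, equals $|z|^{d/r}(e^{i\varphi}s-s^d/d+\text{error})$. By Lemma \ref{lem:zeros}, as $|z|\to\infty$ the error is $o(1+|s|^d)$, uniformly for $k\leq2n$ and $s$ away from $0$.

For fixed $\varphi$, the function $e^{i\varphi}s-s^d/d$ has $r$ simple critical points on the unit circle. Every component of a sublevel set of its real part contains the tail of a ray, see the proof of Lemma \ref{lem:NW}. So through each critical point there is a path that avoids $0$ and on which the real part has a strict non-degenerate maximum at that point. For nearby $\varphi$ and large $|z|$, a small deformation of this path has the same property for the perturbed phase. Let $\delta_j$ be its class. By compactness, finitely many sectors suffice.

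We now use the saddle point method. The $r\times r$ determinant in Lemma \ref{lem:Psi}(b) has modulus asymptotic to a positive multiple of $n^{-r/2}e^{n(\theta_1+\dots+\theta_r)}\prod_{i<j}|\omega_i-\omega_j|$. So $(\delta_j)$ is a basis and (c) holds. By construction $N_z^W(\delta_j)\leq\theta_j(z)$, and (a) follows from (H1). Finally, for $k-n$ fixed we have $\frac1n\log|f_k(z;\delta_j)|\to\widetilde\theta_j$ and $f_k'/(nf_k)\to y_j$. Thus $(A_n-y_j)\Psi_n\delta_j=o(|\Psi_n\delta_j|)$, which gives (b).
\end{proof}

\subsection{The limiting height field}

By Lemma \ref{lem:Psi}(a) and Gronwall's inequality, $\frac1n\log\|\Psi_n(z)\Psi_n(z')^{-1}\|=O(|z-z'|)$ uniformly on compact sets. By Lemmas \ref{lem:Psi}(c) and \ref{lem:saddle}, the numbers $\frac1n\log\|\Psi_n^{\pm1}\|$ have finite limits at one point. Hence the following limits are finite and locally Lipschitz in $z$, uniformly in $\xi$ and $\gamma\neq0$:
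\begin{align*}
\beta_\xi(z)&=\lim\tfrac1n\log|\Psi_n(z)b_1\wedge\dots\wedge\Psi_n(z)b_k|,\qquad(b_i)\text{ a basis of }\xi,\\
N_z(\gamma)&=\inf\big\{\lim\tfrac1n\log|\Psi_n(z)\gamma^{(n)}|:\gamma^{(n)}\to\gamma\big\}.
\end{align*}
The functions $\beta_\xi$ are subharmonic, and $\beta_{\C^d}$ is harmonic. The singular value decomposition shows that $N_z$ is a height. Its ordered weights $u_{(k)}(z)$ are the limits of $\frac1n\log$ of the singular values of $\Psi_n(z)$, and the limits of the right singular vectors form an adapted basis. So $N$ is a height field and $s_d=\beta_{\C^d}$. By \eqref{eq:symmetry}, $N_{\bar z}(\gamma^*)=N_z(\gamma)$.

\begin{lemma}\label{lem:split}
\begin{itemize}
\item[\rm(a)] Let $z\notin\R$. Then $N_z(\gamma_0)=u_0(z)$, and $\gamma_0$ together with any basis of $H$ adapted to $N_z|_H$ is adapted to $N_z$.
\item[\rm(b)] In each sector of Lemma {\rm\ref{lem:saddle}}, the basis $\gamma_0,\delta_1,\dots,\delta_r$ is adapted to $N_z$, with weights $u_0,\widetilde\theta_1,\dots,\widetilde\theta_r$. If $\xi$ is spanned by part of this basis, then $\beta_\xi=N[\xi]$ in the sector.
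\item[\rm(c)] The eigenvalues of $A(z)$ are distinct for $z$ outside a finite set $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Lemma \ref{lem:Psi}(c) gives $N_z(\gamma_0)\leq\beta_{\C\gamma_0}(z)\leq u_0(z)$, and $N_z(\gamma)\geq u_0(z)$ for $\gamma\notin H$. It follows that $N_z(\gamma_0+\gamma)=\max(u_0(z),N_z(\gamma))$ for $\gamma\in H$. This is (a).

By \eqref{eq:eta}, the function $U^\nu+\sum_{j\geq1}(\widetilde\theta_j-\theta_j)$ extends to a harmonic function on $|z|>R$ that is symmetric in the real axis and vanishes at infinity. By Hadamard's inequality and Lemma \ref{lem:saddle}(b),(c), it is non-negative. So it is zero, that is, $\beta_{\C^d}=u_0+\sum\widetilde\theta_j$. Since $N_z(\delta_j)\leq\widetilde\theta_j$, the first claim of (b) follows from (H1). The second follows from Hadamard's inequality for $\xi$ and for the complementary span $\xi'$, together with $\beta_{\C^d}\leq\beta_\xi+\beta_{\xi'}$. Both claims extend to real $z$ by continuity.

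We have $\Tr A=2\partial\beta_{\C^d}$ and $y_j=2\partial\widetilde\theta_j$. So on $\Omega$ the eigenvalues of $A$ are $y_1,\dots,y_r$ and $2\partial u_0=V'+O(1/z)$. These are distinct for large $z$, so the discriminant is a non-zero polynomial. This proves (c).
\end{proof}

\subsection{Local analysis}

The next lemma rests on the classical WKB construction, see \cite{Was}. We include the argument because $A_n$ depends on $n$.

\begin{lemma}\label{lem:WKB}
Let $z_0\notin Z$, and let $\phi_1,\dots,\phi_d$ be the primitives of the eigenvalues of $A$ that vanish at $z_0$. There is a neighborhood of $z_0$ on which, for every $\xi$,
\begin{equation}\label{eq:WKB}
\beta_\xi=\max_{|S|=\dim\xi}\big(c_S(\xi)+\Re\phi_S\big)
\end{equation}
with constants $c_S(\xi)\in[-\infty,\infty)$. For each complete flag $F$ and each $z$ outside a closed null set, the maximizing sets $S$ for $F_1,\dots,F_d$ are unique and nested.
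\end{lemma}

\begin{proof}
Near $z_0$ write $A_n=T_n\Phi_n'T_n^{-1}$, where $\Phi_n=\diag(\phi_{j,n})\to\diag(\phi_j)$ and $T_n^{\pm1}$ are analytic and uniformly bounded. Put $B_n=T_n^{-1}T_n'$ and $\phi_{ij}=\phi_{i,n}-\phi_{j,n}$. Choose a direction in which no $\Re(\phi_i-\phi_j)$ with $i\neq j$ has derivative zero at $z_0$. Take a small thin rhombus centered at $z_0$ with its long diagonal in that direction. For each pair $i,j$, one of the two acute vertices, $z_{ij}$, is such that $\Re\phi_{ij}$ is non-increasing along all segments from $z_{ij}$ into the rhombus. The matrix $T_nKe^{n\Phi_n}$ solves the differential system if
\[
K_{ij}(z)=\delta_{ij}-\int_{z_{ij}}^ze^{n(\phi_{ij}(z)-\phi_{ij}(s))}(B_nK)_{ij}(s)\ud s .
\]
The exponentials have modulus at most $1$. If the rhombus is small, the contraction principle gives an analytic solution $K_n$ with $\|K_n-I\|\leq1/2$. Therefore $\Psi_n=T_nK_ne^{n\Phi_n}G_n$ with a constant matrix $G_n$. This gives \eqref{eq:WKB}, where $c_S(\xi)$ is the exponential rate of the corresponding coordinate of $G_nb_1\wedge\dots\wedge G_nb_k$.

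Remove the curves on which two finite terms in \eqref{eq:WKB} are equal for sets that differ by one exchange. At a remaining point, let $S$ be a maximizer. The space $e^{n\Phi_n}G_n\xi$ is a graph over the coordinate subspace $\C^S$. The entries of the matrix describing this graph are, up to sign, the ratios of the Pl\"ucker coordinates for $S'$ and $S$, where $S'$ differs from $S$ by one exchange. They tend to $0$. So $e^{n\Phi_n}G_n\xi\to\C^S$, which shows that $S$ is unique and that nested spaces have nested maximizers.
\end{proof}

\begin{proposition}\label{prop:limit}
\begin{itemize}
\item[\rm(a)] The function $z\mapsto N_z[\xi]$ is subharmonic for every $\xi$.
\item[\rm(b)] Near each $z_0\notin Z$, the weights of $N$ are the functions $\Re\phi_j$, each shifted by a constant. In every disk, the set where two weights coincide is a finite union of analytic arcs.
\end{itemize}
\end{proposition}

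\begin{proof}
We first check that $(\beta_\xi)$ calibrates $N$. Choose a flag $F$ that is in general position with respect to the limiting singular vectors at each point of a countable dense set. Then $\beta_{F_k}$ is the sum of the $k$ largest weights at these points, and by continuity everywhere. This gives (i), and it gives (ii) for this flag. By Lemma \ref{lem:WKB}, for every flag the $g_k^F$ are almost everywhere a permutation of the $\nabla\Re\phi_j$. So (ii) holds for all flags. Property (iii) follows from Lemma \ref{lem:split}(b) and \eqref{eq:symmetry}.

(a) Let $f\geq0$ be a test function and $\varepsilon>0$. Define a height field $N^\varepsilon$ by
\[
\{N_z^\varepsilon\leq h\}=\{N_z\leq h\}+\big(\xi\cap\{N_z\leq h+\varepsilon f(z)\}\big).
\]
Take a complete flag $F$ that contains $\xi$, and put $b_k=N[F_k]-N[F_{k-1}]$. By (H3), the weights of $N^\varepsilon$ are $b_k-\varepsilon f$ for $k\leq\dim\xi$, and $b_k$ for the other $k$. Lemma \ref{lem:Dirichlet} gives
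\[
0\leq\int\big(|\nabla N^\varepsilon|^2-|\nabla N|^2\big)=-2\varepsilon\int\nabla f\cdot\nabla N[\xi]+O(\varepsilon^2).
\]
So $N[\xi]$ is subharmonic.

(b) Lemma \ref{lem:Dirichlet} with $\widetilde N=N$ shows that $\nabla u_{(k)}=g_k^{F(z)}$ almost everywhere. The weights thus have distinct gradients, and so they are distinct almost everywhere. On a component of $\{u_{(k)}<u_{(k+1)}\}$ with sublevel space $\xi$, we find that $\beta_\xi-s_k$ is constant. Since $\beta_\xi$ is subharmonic and $s_k$ is superharmonic, $\beta_\xi$ is harmonic there.

We now work in the neighborhood from Lemma \ref{lem:WKB}. Near a point $z$ with $u_{(k)}(z)<u_{(k+1)}(z)$, the harmonic function $\beta_\xi$ coincides with exactly one term in \eqref{eq:WKB}. Denote the index set of that term by $S_k(z)$, and put $S_d=\{1,\dots,d\}$. Where they are defined, the sets $S_k(z)$ are locally constant and nested. Let $\widehat u_j(z)=u_{(k)}(z)$, where $k$ is the smallest index for which $S_k(z)$ is defined and contains $j$. The $\widehat u_j$ are the weights in some order. They are continuous, since a gap between weights at $z$ persists near $z$ with the same set $S_k$. Almost everywhere all $S_k$ are defined, and then $\nabla\widehat u_j=\nabla\Re\phi_j$. Hence $\widehat u_j-\Re\phi_j$ is constant.

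Continuation around a point $z_1\in Z$ permutes the $\widehat u_j$. They are therefore single-valued and bounded as functions of $(z-z_1)^{1/d!}$, and hence harmonic at $0$ in that variable. The differences $\widehat u_i-\widehat u_j$ are non-constant harmonic functions, so their zero sets consist locally of finitely many analytic arcs. Compactness completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{th:main} and \ref{th:exist}}\label{sec:main}

\subsection{An auxiliary lemma}

We need a numbering that is analytic on all of $\Omega$, since this will make the energy finite. It comes from a flag, chosen as follows.

For $i\neq j$, the leading term of $\theta_i-\theta_j$ on $\Omega$ is a non-zero multiple of $|z|^{d/r}\cos(\frac dr\arg z+\text{const})$. Call a ray \emph{generic} if none of these leading terms vanishes on it. Fix a generic ray $\arg z=\varphi_0$ with $\pi/4<\varphi_0<3\pi/4$. Label the branches so that $\theta_1<\dots<\theta_r$ far out on this ray. There the sublevel spaces of $N^W$ form a constant flag $F_1\subset\dots\subset F_r=H$. This flag does not depend on $V$.

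\begin{lemma}\label{lem:flag}
For large $R$, the set $\Omega$ can be divided into finitely many closed sectors, each with a basis $\gamma_j\in F_j\setminus F_{j-1}$ of $H$ such that $N_z^W(\gamma_j)=\theta_j(z)$ and $N_z(\gamma_j)=\widetilde\theta_j(z)$ throughout the sector.
\end{lemma}

\begin{proof}
Divide $\Omega$ by generic rays, including $\arg z=\varphi_0$, into closed sectors that are contained in those of Lemma \ref{lem:saddle}. Consecutive zeros of each leading term are an angle $\pi r/d\geq3\pi/4$ apart. So each leading term has at most one zero in $[0,\varphi_0]$ and at most one in $[\varphi_0,\pi]$.

We treat the sectors one after the other, moving away from $\varphi_0$. On the initial ray of a sector we have vectors $\gamma_j\in F_j\setminus F_{j-1}$ with $N^W(\gamma_j)=\theta_j$, either from the definition of $F$ or from the previous sector. By Lemma \ref{lem:saddle}(a), $\gamma_j$ is a non-zero multiple of $\delta_j$ plus a combination of those $\delta_i$ for which $\theta_i<\theta_j$ on this ray. We remove the terms with $i<j$ by subtracting multiples of $\gamma_i$, in decreasing order of $\theta_i$. This keeps $\gamma_j$ in $F_j\setminus F_{j-1}$.

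Each remaining $i$ has $i>j$, so the leading term of $\theta_i-\theta_j$ has already changed sign and cannot vanish again. For large $R$ we therefore have $\theta_i<\theta_j$ and $\widetilde\theta_i<\widetilde\theta_j$ in the whole sector. The claim follows from Lemmas \ref{lem:saddle}(a) and \ref{lem:split}(b).
\end{proof}

\subsection{Proof of Theorem \ref{th:exist}}

\begin{proof}
For $\Im z\geq0$ and $j=1,\dots,r$ we put
\[
\theta_j(z)=N_z^W[F_j]-N_z^W[F_{j-1}],\qquad u_j(z)=N_z[F_j]-N_z[F_{j-1}],
\]
and we set $\theta_j(\bar z)=\theta_j(z)$, $u_j(\bar z)=u_j(z)$. By Lemma \ref{lem:NW} and (H3), this defines a numbering that depends only on $W$. By Lemma \ref{lem:flag}, it agrees on $\Omega$ with the analytic numbering, and $u_j=\widetilde\theta_j$ there. By Lemma \ref{lem:split}(a), the function $u_0$ from \eqref{eq:u0} has the locally Lipschitz extension $N[\C^d]-N[H]$ to $\C$.

In the upper half-plane, let $\Gamma$ consist of the circle $|z|=R$, the dividing rays of Lemma \ref{lem:flag}, and the points in $|z|\leq R$ where two weights of $N$ coincide. We add the mirror image and the real line. By Proposition \ref{prop:limit}(b), there are finitely many arcs and faces. On the unbounded upper faces we use the bases of Lemma \ref{lem:flag}. On a bounded upper face the sublevel spaces of $N$ form a constant complete flag. By (H3) there is then one basis $\gamma_j\in F_j\setminus F_{j-1}$ that is adapted to $N_z|_H$ for all $z$ in the face. On the lower faces we use the bases $(\gamma_j^*)$. This is a cut system $\cC$. By Lemma \ref{lem:split}(a) we have $u\in\cK$ and $N^u=N$.

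Define
\[
\nu_j=-\frac1{2\pi}\Delta\sum_{i<j}(u_i-\theta_i)=\sigma_j-\frac1{2\pi}\Delta(u_0+\dots+u_{j-1}),\qquad j=1,\dots,r .
\]
Then \eqref{eq:u0} gives
\begin{equation}\label{eq:nu1}
\nu_1=\nu .
\end{equation}
The $u_i$ and $\theta_i$ are locally Lipschitz, and harmonic away from $\R$ and finitely many bounded analytic arcs. By \eqref{eq:u0} and \eqref{eq:eta}, $u-\Theta$ is bounded and its gradient is $O(|z|^{-1-1/r})$ at infinity. This proves (b), and it shows that $\nu_j$ has finite energy and mass $m_j$, and that $U^{\nu_j}+m_jL$ is bounded and continuous. The harmonic function $\sum_{i=0}^r(u_i-\theta_i)$ is constant by Lemma \ref{lem:saddle}(c). So \eqref{eq:u} holds.

By Proposition \ref{prop:limit}(a) and (H2), the functions in Definition \ref{def:S} are continuous and subharmonic. Near a point outside $\Gamma_S$ we have $u_S=N[\xi]$, where $\xi$ is the span of $\{\gamma_j:j\in S\}$. Hence $\vec\nu$ is admissible. In the upper half-plane $u_0+\dots+u_{j-1}=N[\C\gamma_0+F_{j-1}]$ is subharmonic, which gives (c) by symmetry.

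It remains to show that $E(\vec\nu)<\infty$. Let $R''>R'>R$. As in the proof of Lemma \ref{lem:admissible}, we lift the terms $j\geq1$ of $D((\chi_{R''}-\chi_{R'})\Theta,u)$ to the $\omega$-plane. By \eqref{eq:eta}, the $u_j$ lift to one harmonic function near infinity, and $u_0$ is harmonic there as well. So this Dirichlet product vanishes, and the limit in \eqref{eq:energy3} is finite.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

\begin{proof}
Apply Proposition \ref{prop:compare} to the pair just constructed. This gives parts (a) and (b), with $\cE^*=E(\vec\nu)$. Keeping only the term $j=0$ in \eqref{eq:stability} and using \eqref{eq:nu1}, we get
\[
\cE(\cC)+\tfrac12I(\nu_1^\cC-\nu)\leq\cE^*
\]
for every cut system $\cC$. If $\cC$ is optimal, then $\nu=\nu_1^\cC$. Since optimality does not involve the ultrafilter, the limit $\nu$ of $\nu(p_{n,n})$ is the same along all free ultrafilters. By Lemma \ref{lem:zeros} these measures live on a fixed compact interval, so the whole sequence converges. This proves (c).
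\end{proof}

\section{Proof of Theorem \ref{th:examples}}\label{sec:examples}

\subsection{Proof of part (a)}

\paragraph{The cut system.}
The polynomial $W'$ maps each axis to itself. So for $z$ in the open first quadrant there is exactly one solution $\omega_j(z)$ in the $j$th open quadrant, for $j=1,2,3$. We extend this numbering by $\theta_j(-z)=\theta_j(\bar z)=\theta_j(z)$. We take $\Gamma=\R\cup i\R$, and in all quadrants
\[
\gamma_1=e_0-e_2,\qquad\gamma_3=e_1-e_3 .
\]
In the four quadrants we let $\gamma_2$ be $e_1-e_2$, $e_1-e_0$, $e_3-e_0$ and $e_3-e_2$, respectively.

By symmetry it suffices to check \eqref{eq:atinfinity} in the first quadrant. For generic $z$, the paths of steepest descent $\delta_j$ through the $\omega_j$ form a basis of $H$ with $N_z^W(\delta_j)\leq\theta_j$. The descent flow $\dot y=\overline{W'(y)-z}$ crosses $\R$ upwards and $i\R$ to the left. Hence $\delta_2=\pm\gamma_2$, while $\gamma_1$ is in the span of $\delta_1,\delta_2$, and $\gamma_3$ is in the span of $\delta_2,\delta_3$. So it is enough that $\theta_2\leq\min(\theta_1,\theta_3)$ for large $z$. Away from the axes this follows from the leading terms. Near the axes we use that, far out, $\theta_1=\theta_2$ on $i\R$ and $\theta_2=\theta_3$ on $\R$, together with
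\[
\frac{\partial(\theta_1-\theta_2)}{\partial\Re z}=\Re(\omega_1-\omega_2)>0,\qquad
\frac{\partial(\theta_3-\theta_2)}{\partial\Im z}=\Im(\omega_2-\omega_3)>0 .
\]

The data \eqref{eq:data} are as follows. On $\R$ we have $V_1(x)=V(x)+\min_{y\in\R}(W(y)-xy)$. If $W(y)-xy$ has three real critical points, then $V_3(x)$ is the difference between its local maximum and its higher local minimum, and otherwise $V_3(x)=0$. The measure $\sigma_2$ lives on $i\R$ and has density $\frac1\pi\max_j\Re\omega_j$. These are the data of \eqref{eq:DGK}. In addition, $V_2\leq0$ on $i\R$, with equality on $\supp(\sigma_2)$. Finally $\sigma_3\leq0$, and its support is the closure of the set of real $x$ for which two of the $\omega_j(x)$ are non-real.

\paragraph{The S-property.}
Let $\vec\nu$ be the minimizer of \eqref{eq:DGK}. We use the following facts from \cite[Theorem 1.1]{DKM}, see also \cite[Section 2.1]{DKM2} and \cite{HK}. The three measures are symmetric about $0$. The support of $\nu_1$ is a finite union of bounded intervals. The supports of $\sigma_2-\nu_2$ and $\nu_3$ are the two axes, each with at most one bounded interval around $0$ removed, and the interval removed from $\R$ does not meet $\supp(\sigma_3)$. With $u$ as in \eqref{eq:u}, $\ell_1=\ell_2=\ell_3=0$ and a suitable $\ell_0$, the Euler-Lagrange conditions and the sign of $V_2$ give
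\begin{equation}\label{eq:EL}
\begin{aligned}
u_1&\leq u_0\ \text{ on }\R,&&\text{with equality on the support of }\lambda_{10}=\nu_1,\\
u_1&\leq u_2\ \text{ on }i\R,&&\text{with equality on the support of }\lambda_{12}=\sigma_2-\nu_2,\\
u_3&\leq u_2\ \text{ on }\R,&&\text{with equality on the support of }\lambda_{32}=\nu_3-\sigma_3 .
\end{aligned}
\end{equation}
The three pairs $(i,j)$ in \eqref{eq:EL} correspond to the three changes of basis $\gamma_j\mapsto\gamma_j\pm\gamma_i$ in our cut system. The positive measure $2\pi\lambda_{ij}$ appears with a plus sign in $\Delta u_i$ and with a minus sign in $\Delta u_j$. So $\vec\nu$ is admissible, and $E(\vec\nu)$ is the finite value of \eqref{eq:DGK}.

The potential of $\nu_2$ is continuous because $0\leq\nu_2\leq\sigma_2$. The potentials of $\nu_1$ and $\nu_3$ are then continuous by \eqref{eq:EL} and the continuity principle. Hence $u\in\cK$. Near infinity, \eqref{eq:EL} and the reflection principle glue the functions $u_j-\Theta_j$, $j=1,2,3$, into one harmonic function of $\omega$. Its Dirichlet integral is finite, so it is bounded. Thus the functions $U^{\nu_j}+m_jL$ are bounded.

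Consider a point of an axis, other than $0$ and the endpoints of the supports, and a pair $(i,j)$ that belongs to this axis. Near the point, $u_i+u_j$ is harmonic, and $g=u_i-u_j$ is symmetric in the axis and not identically zero. Outside $\supp(\lambda_{ij})$ the function $g$ is harmonic, and it is negative on the axis except at isolated points. Where $g<0$, the change of basis does not affect the height. Inside $\supp(\lambda_{ij})$, except at isolated points, we have locally $g=|\widetilde g|$ with $\widetilde g$ harmonic. There we replace $\gamma_i,\gamma_j$ by the vectors $\gamma_j$ of the two adjacent faces. The new basis is adapted on both sides, with the harmonic weights $\frac12(u_i+u_j\pm\widetilde g)$. The two pairs on $\R$ are disjoint, so they can be treated simultaneously.

It follows from (H2) that, outside a closed countable set, $N^u[\xi]$ is locally a maximum of harmonic functions. Being continuous, it is subharmonic on $\C$. So the pair has the S-property, and part (a) follows from Theorems \ref{th:S} and \ref{th:main}. \qed

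\subsection{Proof of part (b)}

Integrating out $x$ shows that the $q_k$ are orthogonal with respect to $e^{-nP}$, where $P(y)=y^6/6-by^2/2$. Hence $\mu$ is the equilibrium measure in the field $P$ \cite{ST}. Put
\[
y=a(s+s^{-1}),\qquad G=a^5\big(s^{-5}+5s^{-3}+\tfrac{130}{27}s^{-1}\big),\qquad|s|>1 .
\]
Then $G=1/y+O(y^{-3})$ at infinity, and
\[
P'(y)-2G=a^5(s-s^{-1})\big((y/a)^4+2(y/a)^2+\tfrac{22}{27}\big).
\]
The last factor is positive on $\R$. So $G$ is the Cauchy transform of a probability measure on $[-2a,2a]$ that satisfies the Euler-Lagrange conditions, and this measure is $\mu$. Equation \eqref{eq:yj} becomes
\[
z=z(s)=y^5-G=a^5\big(s^5+5s^3+10s+\tfrac{140}{27}s^{-1}\big).
\]
By Lemma \ref{lem:saddle}(b) and analytic continuation, $y(s)$ is an eigenvalue of $A(z(s))$ for every $s\neq0$. We compute
\[
s^2z'(s)=5a^5\big(s^2-\tfrac13\big)\big(s^4+\tfrac{10}3s^2+\tfrac{28}9\big).
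\]
The last factor vanishes at the points $s_0$ with $s_0^2=\frac13(-5\pm i\sqrt3)$. At these points $z(s_0)=\frac43a^5s_0$ and $y'(s_0)\neq0$.

Let $\cC$ be optimal, and let $v$ be the potential vector of its minimizer. By \eqref{eq:stability} and Proposition \ref{prop:limit}(b), the functions $2\partial v_j$ are almost everywhere the eigenvalues of $A$. Suppose that $z(s_0)$ is not in the support of any $\sigma_j-\nu_j^\cC$. Then all $2\partial v_j$ are analytic near $z(s_0)$. So for some $j$ we have $y(s)=2\partial v_j(z(s))$ near $s_0$. Since $z'(s_0)=0$, this forces $y'(s_0)=0$, a contradiction. \qed

\end{document}
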